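\documentclass{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\hyp}{\mathbb{H}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\di}{\,\mathrm{d}}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\Odr}{\mathrm{O}}
\DeclareMathOperator{\RE}{Re}

\numberwithin{equation}{section}

\title[P\'olya's inequality on spherically symmetric manifolds]{P\'olya's inequality for geodesic balls on spherically symmetric manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that all Dirichlet eigenvalues of a geodesic ball centred at the pole of a spherically symmetric manifold satisfy P\'olya's inequality, provided that the scalar curvature is nonpositive. The dimension, the radius and the warping function are otherwise arbitrary, and the same holds for spherical shells. A negative upper bound on the curvature gives an additional spectral shift, which is optimal for surfaces.

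The proof treats the angular momentum as a complex variable and uses neither special functions nor lattice point counting. It also gives explicit lower bounds for the whole spectrum in positive curvature, and the Cwikel--Lieb--Rozenblum inequality with the semiclassical constant for radially nondecreasing potentials on a Euclidean ball.
\end{abstract}

\maketitle

\section{Introduction}

The eigenvalues of a geodesic ball on a spherically symmetric manifold can be expressed through classical special functions only for a few metrics. One therefore looks for explicit bounds in terms of the geometry. Borisov and Freitas~\cite{bofr} studied this question for the first eigenvalue. They obtained two-sided bounds in constant curvature and asymptotic expansions for a general metric, the first correction at small radius being given by the scalar curvature. Here we consider the whole spectrum, at every radius and for a general metric.

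The natural benchmark is the leading term in Weyl's law. For an $n$-dimensional domain $\Omega$ with Dirichlet eigenvalues $\lambda_1(\Omega)\leqslant\lambda_2(\Omega)\leqslant\dots$, this is
\[
\Pi_k(\Omega):=4\pi^2\left(\frac{k}{v_n|\Omega|}\right)^{2/n},
\]
where $v_n$ is the volume of the Euclidean unit ball. P\'olya conjectured that $\lambda_k(\Omega)\geqslant\Pi_k(\Omega)$ for all $k$ and all Euclidean domains, and proved it for tiling domains~\cite{poly}.

The case of Euclidean balls remained open until the work of Filonov, Levitin, Polterovich and Sher~\cite{flps}. They later treated planar annuli, with computer assistance~\cite{flps2}, and Li treated spherical shells~\cite{li}. Tang and Wang have recently announced a proof for all bounded simply connected planar domains~\cite{tawa}. In curved spaces, Dai and Zhao~\cite{dazh} proved that balls in $\hyp^n$ satisfy the stronger inequality $\lambda_k>(n-1)^2/4+\Pi_k$, which Laptev conjectured for all hyperbolic domains. On the other hand, P\'olya's inequality fails for hemispheres of dimension at least three~\cite{fms}; see~\cite{crit} for other spherical caps. All these results concern constant curvature. In particular, the proofs in~\cite{flps,dazh} start from precise bounds for the phases of Bessel and hypergeometric functions, which have no counterpart for an arbitrary metric.

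We show that for spherically symmetric manifolds the sign of the scalar curvature $\Sc$ is all that is needed. Let $\Omega$ be a geodesic ball $B(r)$ centred at the pole, or a shell bounded by $\partial B(r)$ and a smaller concentric sphere. If $\Sc\leqslant-n(n-1)\kappa^2$ on $B(r)$ for some $\kappa\geqslant0$, then for every $k\geqslant1$
\begin{equation}\label{main}
\lambda_k(\Omega)\geqslant\Pi_k(\Omega)+
\begin{cases}
\kappa^2/4, & n=2,\\
n(n-2)\kappa^2/4, & n\geqslant3
\end{cases}
\end{equation}
(Theorems~\ref{thm:surf} and~\ref{thm:main}). Thus P\'olya's inequality holds for centred balls on every spherically symmetric Cartan--Hadamard manifold. For $n\geqslant3$ it also holds for metrics whose sectional curvature takes both signs. For $n=2$, inequality~\eqref{main} extends Laptev's shifted inequality for disks to variable curvature. Euclidean balls, annuli and shells are the simplest special cases, and they receive a common short proof.

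The main tool is a one-dimensional inequality of Lieb--Thirring type. Let $-\nu_j^2$, $\nu_j>0$, be the negative Dirichlet eigenvalues of $-\mathrm{d}^2/\mathrm{d}x^2-Q$ on an interval. If $Q>0$ and $Q'\geqslant2Q$, then
\begin{equation}\label{intro:lt}
\sum_j\Big(\nu_j+\frac12\Big)^p\leqslant\ell_p\int Q^{\frac{p+1}{2}}\di x,\qquad
\ell_p:=\frac1{2\pi}\int_{-1}^1(1-y^2)^{p/2}\di y,
\end{equation}
for $p=1$ and for all $p\geqslant2$ (Theorem~\ref{thm:lt}). The constant $\ell_p$ is the semiclassical one. For general potentials it is too small when $p<3$, even without the term $1/2$~\cite{lith}. That term is exactly what is needed to absorb the error in counting spherical harmonics.

Several ideas in the proof come from earlier work. Counting eigenvalues through the critical angular momenta $\nu_j$ goes back to Glaser, Grosse and Martin~\cite{ggm}. The closest precedent is due to Baur~\cite{baur}, who deduced P\'olya's inequality for the Euclidean disk from an exact sum rule for the zeros of $\nu\mapsto J_\nu(x)$, and asked for a similarly direct proof in higher dimensions. We bound sums of zeros as in the trace formulae of Zakharov and Faddeev~\cite{zafa}, and we pass to higher moments as Aizenman and Lieb did~\cite{aili}. The new ingredient is the use of Sonin's classical monotonicity argument~\cite[\S7.31]{szeg} for \emph{complex} angular momenta. It shows that the Jost function is a contraction in the half-plane $\RE\nu\geqslant-1/2$, and this produces both the constant and the shift in~\eqref{intro:lt}.

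Section~\ref{sec:prelim} contains the reduction to one dimension and three auxiliary facts. The case $p=1$ of~\eqref{intro:lt} is proved in Section~\ref{sec:trace} and applied there to surfaces. Higher moments are treated in Section~\ref{sec:moments}, and the results in arbitrary dimension are derived in Section~\ref{sec:dim}.

\section{Notation and preliminaries}\label{sec:prelim}

Let $M$ be a smooth $n$-manifold, $n\geqslant2$, with metric $\mathrm{d}t^2+f^2(t)\di\theta^2$. Here $\mathrm{d}\theta^2$ is the round metric on $\sph^{n-1}$, $f(0)=0$, $f'(0)=1$ and $f>0$ on $(0,r]$. Its scalar curvature is
\begin{equation}\label{scal}
\Sc=-2(n-1)\frac{f''}{f}+(n-1)(n-2)\frac{1-(f')^2}{f^2}.
\end{equation}
Throughout, $\Omega$ is either the ball $B(r)=\{t<r\}$ or a shell $\{r_0<t<r\}$. We write $\omega_{n-1}=nv_n$ for the volume of $\sph^{n-1}$, and
\[
h:=\frac{n-2}{2},\qquad c_n:=\frac{n-2}{4(n-1)},\qquad C_n:=\frac{v_n}{(2\pi)^n},
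\]
so that $\Pi_k(\Omega)=(k/(C_n|\Omega|))^{2/n}$. We have $\ell_{n-1}=v_n/(2\pi v_{n-1})$ and $v_nv_{n-1}=2(2\pi)^{n-1}/n!$, whence
\begin{equation}\label{const}
\frac{2\ell_{n-1}}{(n-1)!}=C_n\omega_{n-1}.
\end{equation}

The curvature hypothesis is used in the following form.

\begin{lemma}\label{lem:curv}
If $\Sc\leqslant-n(n-1)\kappa^2$ on $B(r)$, then $f'\geqslant\sqrt{1+\kappa^2f^2}$ on $[0,r]$.
\end{lemma}

\begin{proof}
The function $m=f^{n-2}\big((f')^2-1-\kappa^2f^2\big)$ vanishes at zero, and~\eqref{scal} gives
\[
m'=-f^{n-1}f'\Big(\frac{\Sc}{n-1}+n\kappa^2\Big).
\]
Hence $m\geqslant0$ as long as $f'>0$. In particular $f'$ stays at least $1$ and cannot reach zero.
\end{proof}

We shall work in the conformal variable
\[
x=-\int_t^r\frac{\mathrm{d}t'}{f(t')}\leqslant0,
\]
in which the metric is $f^2(\mathrm{d}x^2+\mathrm{d}\theta^2)$. Primes on $f$ always refer to $t$, so that $\mathrm{d}f/\mathrm{d}x=ff'$.

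Given a compact interval $J=[x_1,0]$ and a real $P\in C(J)$, we denote by $-\nu_1^2<-\nu_2^2<\dots$ the negative Dirichlet eigenvalues of $-\mathrm{d}^2/\mathrm{d}x^2-P$ on $J$. The numbers $\nu_j=\nu_j(P)$ are taken to be positive, and there are finitely many of them. The form
\begin{equation}\label{formh}
\fh_\nu[u]:=\int_J\big((u')^2+(\nu^2-P)u^2\big)\di x
\end{equation}
with $\nu=\nu_j$ is nonpositive on the span of the first $j$ eigenfunctions.

\begin{lemma}\label{lem:red}
Let $q=q(t)$ be smooth on $[0,r]$. Suppose that the form
\begin{equation}\label{conf}
\int_\Omega\big(|\nabla\psi|^2+c_n\Sc\psi^2-q\psi^2\big)
\end{equation}
is negative definite on a $k$-dimensional subspace of $H^1_0(\Omega)$, $k\geqslant1$. Then $q$ is positive somewhere. Moreover, there is a compact interval $J=[x_1,0]$, corresponding to a shell contained in $\Omega$, such that the numbers $\nu_j=\nu_j(qf^2)$ satisfy
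\begin{equation}\label{count}
k\leqslant\frac{2}{(n-1)!}\sum_{\nu_j>h}\Big(\nu_j+\frac12\Big)^{n-1}.
\end{equation}
\end{lemma}

\begin{proof}
A point has zero capacity, so we may assume that the subspace consists of smooth functions supported in a shell $J\times\sph^{n-1}$. Put $\psi=f^{-h}u$. Then
\[
\int_\Omega|\nabla\psi|^2=\iint\big((u_x-hf'u)^2+|\nabla_\theta u|^2\big)
=\iint\big(u_x^2+|\nabla_\theta u|^2+(hff''+h^2(f')^2)u^2\big),
\]
where the double integrals are taken with respect to $\mathrm{d}x\di\theta$. By~\eqref{scal} we have $c_n\Sc f^2=h^2-hff''-h^2(f')^2$. The form~\eqref{conf} therefore equals
\[
\iint\big(u_x^2+|\nabla_\theta u|^2+(h^2-qf^2)u^2\big),
\]
which gives the first assertion.

On spherical harmonics of degree $l$ this form reduces to $\fh_{l+h}$ with $P=qf^2$. Thus $k$ is at most the sum over $j$ of the number of independent spherical harmonics with $l+h<\nu_j$. The harmonics of degree at most $l$ span a space of dimension
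\[
\binom{l+n-1}{n-1}+\binom{l+n-2}{n-1}=\frac{2l+n-1}{(n-1)!}\prod_{i=1}^{n-2}(l+i)
\leqslant\frac{2}{(n-1)!}\Big(l+h+\frac12\Big)^{n-1},
\]
by the inequality between arithmetic and geometric means. This proves~\eqref{count}.
\end{proof}

The next three lemmas are elementary. The first bounds a sum of zeros, the second gives the asymptotics needed to apply it, and the third produces the zeros.

\begin{lemma}\label{lem:jensen}
Let $F$ be bounded and continuous in $\{\RE\xi\geqslant0\}$ and holomorphic in the interior. Suppose that $F(\xi)=1-\alpha/\xi+\Odr(\xi^{-2})$ as $\xi\to+\infty$ along the real axis, with $\alpha$ real. If $F$ vanishes at distinct points $\xi_1,\dots,\xi_m>0$, then
\[
2\sum_j\xi_j\leqslant\alpha+\frac1\pi\int_\R\log^+|F(\iu s)|\di s.
\]
\end{lemma}

\begin{proof}
The function $G(\xi)=F(\xi)\prod_j(\xi+\xi_j)/(\xi-\xi_j)$ is bounded and holomorphic, and $|G|=|F|$ on the imaginary axis. Hence $\log|G|$ is majorised by the Poisson integral of $\log^+|F|$. For $\xi>0$ this gives
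\[
\xi\log|G(\xi)|\leqslant\frac1\pi\int_\R\frac{\xi^2}{\xi^2+s^2}\log^+|F(\iu s)|\di s.
\]
The left-hand side tends to $2\sum_j\xi_j-\alpha$ as $\xi\to+\infty$.
\end{proof}

\begin{lemma}\label{lem:ode}
Let $d,Q\in C[y,0]$ be real, and let $w$ solve
\begin{equation}\label{eqw}
w''+(2\zeta-d)w'+Qw=0,\qquad w(y)=1,\quad w'(y)=\eta.
\end{equation}
Then $w(0)$ is an entire function of $(\zeta,\eta)$, and it is bounded when $\RE\zeta\geqslant0$ and $\eta$ is bounded. If $\zeta\to+\infty$ along the real axis and $\eta=\Odr(\zeta^{-1})$, then
\[
w(0)=1-\frac1{2\zeta}\int_y^0Q\di x+\Odr(\zeta^{-2}).
\]
\end{lemma}

\begin{proof}
Analyticity is standard. With $K(x,z)=\exp\big(-\int_z^x(2\zeta-d)\big)$ we have
\[
w'(x)=\eta K(x,y)-\int_y^xK(x,z)Q(z)w(z)\di z.
\]
Since $|K(x,z)|\leqslant Ce^{-2(x-z)\RE\zeta}$ for $z\leqslant x$, boundedness follows from Gronwall's lemma. In the real limit the same formula gives $w'=\Odr(\zeta^{-1})$, and so $w=1+\Odr(\zeta^{-1})$, uniformly in $x$. Integrating~\eqref{eqw} over $[y,0]$ then gives $2\zeta(w(0)-1)+\int_y^0Q=\Odr(\zeta^{-1})$.
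\end{proof}

\begin{lemma}\label{lem:cross}
For $\xi>0$ consider the forms
\[
\fb_\xi[u]=\int_y^0\big((u')^2+p_\xi u^2\big)\di x+\beta_\xi u^2(y),\qquad u\in H^1(y,0),\quad u(0)=0,
\]
where $p_\xi\in C[y,0]$ and $\beta_\xi\in\R$ depend continuously on $\xi$. Suppose that $\fb_\xi$ is positive definite for large $\xi$, and that $\fb_{\xi_j}\leqslant0$ on a subspace of dimension $j$, for $j=1,\dots,m$. Then there are distinct numbers $\widetilde\xi_j\geqslant\xi_j$ such that, for $\xi=\widetilde\xi_j$, the solution of
\[
u''=p_\xi u,\qquad u(y)=1,\quad u'(y)=\beta_\xi
\]
vanishes at $x=0$.
\end{lemma}

\begin{proof}
The $j$th eigenvalue of the associated Sturm--Liouville problem is continuous in $\xi$, nonpositive at $\xi_j$ and positive for large $\xi$. It therefore vanishes at some $\widetilde\xi_j\geqslant\xi_j$. These points are distinct because the eigenvalues are simple.
\end{proof}

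\section{A trace inequality in the angular momentum}\label{sec:trace}

We first prove~\eqref{intro:lt} for $p=1$, in a form that allows for a variable rate of growth of the potential. The case needed for $\kappa=0$ is $d=1$, $P=Q$.

\begin{lemma}\label{lem:trace}
Let $Q,d\in C^1(J)$ and $P\in C(J)$ satisfy
\[
Q>0,\qquad d\geqslant1,\qquad Q'\geqslant2dQ,\qquad P\leqslant Q+\frac{d'}{2}-\frac{d^2-1}{4}.
\]
Then
\[
\sum_j\big(2\nu_j(P)+1\big)\leqslant\frac12\int_JQ\di x.
\]
\end{lemma}

\begin{proof}
Let $w$ solve~\eqref{eqw} with $y=x_1$ and $\eta=0$, and put $F(\zeta)=w(0)$. For $\RE\zeta\geqslant0$, the Sonin function $E=|w|^2+|w'|^2/Q$ satisfies
\[
E'=-\Big(4\RE\zeta-2d+\frac{Q'}{Q}\Big)\frac{|w'|^2}{Q}\leqslant0,\qquad E(x_1)=1.
\]
Hence $|F|\leqslant1$ in the closed right half-plane.

To find zeros of $F$, take $\zeta>0$, put $g=\zeta-d/2$, and consider
\[
\fb_\zeta[u]=\int_J\big((u')^2+(g^2+g'-Q)u^2\big)\di x+g(x_1)u^2(x_1).
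\]
This form is positive definite for large $\zeta$. By the hypotheses on $d$ and $P$,
\[
g^2+g'-Q=\zeta^2-\zeta d+\frac{d^2}{4}-\frac{d'}{2}-Q\leqslant\Big(\zeta-\frac12\Big)^2-P.
\]
Thus $\fb_\zeta\leqslant\fh_{\zeta-1/2}$ on $H^1_0(J)$, and $\fb_{\nu_j+1/2}$ is nonpositive on a subspace of dimension $j$. The solution appearing in Lemma~\ref{lem:cross} is $u=w\exp\int_{x_1}^xg$. Therefore $F$ has distinct zeros $\widetilde\zeta_j\geqslant\nu_j+1/2$. By Lemma~\ref{lem:ode}, we may apply Lemma~\ref{lem:jensen} with $\alpha=\frac12\int_JQ$, and the result follows.
\end{proof}

\subsection{Application of Lemma~\ref{lem:trace} to surfaces}

In two dimensions the left-hand side of the inequality in Lemma~\ref{lem:trace} is the right-hand side of~\eqref{count}, and nothing more is required.

\begin{thm}\label{thm:surf}
Let $n=2$, and suppose that the Gaussian curvature is at most $-\kappa^2\leqslant0$ on $B(r)$. Then
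\[
\lambda_k(\Omega)\geqslant\frac{\kappa^2}{4}+\frac{4\pi k}{|\Omega|},\qquad k\geqslant1.
\]
\end{thm}

\begin{rem}
Neither constant can be increased. For $4\pi$ this follows from Weyl's law, and for $\kappa^2/4$ by taking large disks in the hyperbolic plane.
\end{rem}

\begin{proof}
Let $\lambda>\max\{\lambda_k(\Omega),\kappa^2/4\}$. Since $c_2=0$, Lemma~\ref{lem:red} applies with $q=\lambda$ and gives $k\leqslant\sum_j(2\nu_j(P)+1)$ for $P=\lambda f^2$. Put
\[
Q=\Big(\lambda-\frac{\kappa^2}{4}\Big)f^2,\qquad d=\sqrt{1+\kappa^2f^2}.
\]
By Lemma~\ref{lem:curv} we have $f'\geqslant d$. Hence $Q'=2f'Q\geqslant2dQ$ and $d'=\kappa^2f^2f'/d\geqslant\kappa^2f^2$. It follows that
\[
\frac{d'}{2}-\frac{d^2-1}{4}\geqslant\frac{\kappa^2f^2}{4}=P-Q.
\]
Since $2\pi\int_Jf^2\di x\leqslant|\Omega|$, Lemma~\ref{lem:trace} yields
\[
k\leqslant\frac12\int_JQ\di x\leqslant\Big(\lambda-\frac{\kappa^2}{4}\Big)\frac{|\Omega|}{4\pi}.
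\]
Letting $\lambda$ decrease, we obtain $\max\{\lambda_k(\Omega),\kappa^2/4\}\geqslant\kappa^2/4+4\pi k/|\Omega|$. The maximum must therefore be $\lambda_k(\Omega)$.
\end{proof}

\section{Moments of higher order}\label{sec:moments}

This section is devoted to the following result.

\begin{thm}\label{thm:lt}
Let $Q\in C^1(J)$ be positive and satisfy $Q'\geqslant2aQ$ for some constant $a>0$. Then, for $p=1$ and for every $p\geqslant2$,
\begin{equation}\label{lt}
\sum_j\Big(\nu_j(Q)+\frac a2\Big)^p\leqslant\ell_p\int_JQ^{\frac{p+1}{2}}\di x.
\end{equation}
\end{thm}

\begin{rem}
The case $p\geqslant2$ does not follow from the case $p=1$ by the usual argument of~\cite{aili}. Subtracting $\sigma^2$ from $Q$ replaces $\nu_j$ by $(\nu_j^2-\sigma^2)^{1/2}$, and integrating in $\sigma$ then recovers only part of the shift. We need to subtract $\sigma^2$ from $(\nu_j+a/2)^2$ instead. Lemma~\ref{lem:sigma} does this at the cost of a small error, and Lemma~\ref{lem:slack} provides a surplus that covers the error.
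\end{rem}

Replacing $Q(x)$ by $a^{-2}Q(x/a)$ replaces $\nu_j$ by $\nu_j/a$ and reduces the theorem to the case $a=1$. For $p=1$ it is then Lemma~\ref{lem:trace} with $d=1$ and $P=Q$, since $\ell_1=1/4$. In the rest of the section we assume that $Q'\geqslant2Q$ and that there is at least one negative eigenvalue. We write
\[
\zeta_j:=\nu_j(Q)+\frac12,\qquad R(\sigma):=\frac14\int_J(Q-\sigma^2)_+\di x.
\]

\begin{lemma}\label{lem:slack}
We have $Q(0)>\zeta_1^2$ and
\[
\int_{\zeta_1}^\infty R(\sigma)\di\sigma\geqslant\frac{(\pi-1)^3}{144}>\frac1{15}.
\]
\end{lemma}

\begin{proof}
We begin with an argument of Calogero~\cite{calo}. Let $u>0$ be the first eigenfunction, so that $u''+Wu=0$ with the increasing function $W=Q-\nu_1^2$. Let $x_*$ be the first zero of $u'$. Then $W(x_*)>0$, since otherwise $u$ would be convex on $[x_1,x_*]$. Hence $u'<0$ on $(x_*,0]$. The angle $\vartheta=\arctan\big(-u'/(\sqrt W u)\big)$ goes from $0$ to $\pi/2$ on this interval, and
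\[
\vartheta'=\sqrt W-\frac{W'}{4W}\sin2\vartheta\leqslant\sqrt W.
\]
Put $U=\sqrt Q$ and $m(x)=\int_{x_*}^xU$. As $\sqrt W\leqslant U$, we get $m(0)\geqslant\pi/2$. Since $U'\geqslant U$ and $U(x_*)>\nu_1$, we also have
\[
U-\zeta_1\geqslant m-\frac12\qquad\text{on }[x_*,0].
\]
In particular $U(0)>\zeta_1$. For $U\geqslant\zeta_1$,
\[
\int_{\zeta_1}^U(U^2-\sigma^2)\di\sigma=\frac13(U-\zeta_1)^2(2U+\zeta_1)\geqslant\frac23(U-\zeta_1)^2U.
\]
Using $U\di x=\mathrm{d}m$, we conclude that
\[
\int_{\zeta_1}^\infty R(\sigma)\di\sigma\geqslant\frac16\int_0^{\pi/2}\Big(m-\frac12\Big)_+^2\di m=\frac{(\pi-1)^3}{144}.
\]
Finally, $(\pi-1)^3>9.8>144/15$.
\end{proof}

\begin{lemma}\label{lem:sigma}
For $0<\sigma<\zeta_1$ we have
\begin{equation}\label{sigma}
\sum_{\zeta_j>\sigma}\sqrt{\zeta_j^2-\sigma^2}\leqslant R(\sigma)+\varepsilon(\sigma),
\end{equation}
where $\varepsilon\geqslant0$ is a function independent of $Q$ with $\int_0^\infty\varepsilon(\sigma)\di\sigma\leqslant1/15$.
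\end{lemma}

\begin{proof}
Let $y$ be the smallest point of $J$ at which $Q\geqslant\sigma^2$. By Lemma~\ref{lem:slack} it exists and $y<0$. For $\RE\xi\geqslant0$ put
\[
\zeta=\zeta(\xi)=\sqrt{\xi^2+\sigma^2},\qquad\nu=\zeta-\frac12.
\]
We take the branch which is holomorphic with positive real part for $\RE\xi>0$, extended by continuity to the imaginary axis. The numbers $\zeta$ and $\xi$ lie in the same closed quadrant, so $|\zeta-\xi|\leqslant|\zeta+\xi|$. As $\zeta^2-\xi^2=\sigma^2$, this gives $|\zeta-\xi|\leqslant\sigma$.

Let $u$ be the solution on $[y,0]$ of
\begin{equation}\label{equ}
u''+(Q-\nu^2)u=0,\qquad u(y)=1,\quad u'(y)=\xi-\frac12,
\end{equation}
and put $F(\xi)=e^{(\xi-1/2)y}u(0)$. We shall apply Lemma~\ref{lem:jensen} to $F$.

\smallskip
\emph{Step 1: behaviour in the half-plane.} The function $w=e^{-\nu(x-y)}u$ solves~\eqref{eqw} with $d=1$ and $\eta=\xi-\zeta$, and $F(\xi)=e^{(\xi-\zeta)y}w(0)$. By Lemma~\ref{lem:ode}, $F$ is bounded and continuous in the closed half-plane and holomorphic inside. For large real $\xi$ we have $\zeta-\xi=\sigma^2/(2\xi)+\Odr(\xi^{-3})$. Therefore
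\begin{equation}\label{Fasy}
F(\xi)=1-\frac1{2\xi}\int_y^0(Q-\sigma^2)\di x+\Odr(\xi^{-2})=1-\frac{2R(\sigma)}{\xi}+\Odr(\xi^{-2}).
\end{equation}

\smallskip
\emph{Step 2: zeros.} For real $\xi>0$ let
\[
\fb_\xi[v]=\int_y^0\big((v')^2+(\nu^2-Q)v^2\big)\di x+\Big(\xi-\frac12\Big)v^2(y).
\]
This form is positive definite for large $\xi$. We compare it with the form~\eqref{formh} for $P=Q$.

Suppose first that $y>x_1$. Then $Q(y)=\sigma^2$, and so $Q\leqslant\sigma^2e^{2(x-y)}$ on $[x_1,y]$. On this interval put
\[
g=\sqrt{\zeta^2-\sigma^2e^{2(x-y)}},\qquad z=g-\frac12.
\]
We have $0<g\leqslant\zeta$, $g(y)=\xi$ and $g'=g-\zeta^2/g$. Hence
\[
z'+z^2=g^2-\frac{\zeta^2}{g}+\frac14\leqslant\zeta^2-Q-\zeta+\frac14=\nu^2-Q.
\]
Integration by parts on $[x_1,y]$ now shows that every $v\in H^1_0(J)$ satisfies
\[
\fh_\nu[v]\geqslant\fb_\xi\big[v|_{[y,0]}\big]+\int_{x_1}^y(v'-zv)^2\di x.
\]
If $y=x_1$, the two forms agree on $H^1_0(J)$.

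In both cases, restriction to $[y,0]$ takes a subspace on which $\fh_\nu\leqslant0$ to a subspace on which $\fb_\xi\leqslant0$. It is injective there: if $v$ vanishes on $[y,0]$, then $v'=zv$ on $[x_1,y]$, and so $v=0$. By Lemma~\ref{lem:cross}, $F$ has distinct zeros
\begin{equation}\label{zeros}
\widetilde\xi_j\geqslant\sqrt{\zeta_j^2-\sigma^2},\qquad\text{one for each }\zeta_j>\sigma.
\end{equation}

\smallskip
\emph{Step 3: the imaginary axis.} In this step we use the variable $\varrho=e^{x-y}\in[1,e^{-y}]$, and a dot denotes $\mathrm{d}/\mathrm{d}\varrho$. Put $\varphi=\sqrt\varrho\,u$ and $q=Q/\varrho^2$. The hypothesis $Q'\geqslant2Q$ says that $q$ is nondecreasing, and $q(1)\geqslant\sigma^2$. For $\xi=\iu s$, problem~\eqref{equ} becomes
\[
\ddot\varphi+\Big(q-\frac{\zeta(\zeta-1)}{\varrho^2}\Big)\varphi=0,\qquad\varphi(1)=1,\quad\dot\varphi(1)=\iu s,
\]
and $|F(\iu s)|=|\varphi(e^{-y})|$. By complex conjugation it is enough to consider $s\geqslant0$.

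Let first $s>\sigma$. Then $\zeta=\iu\tau$ with $\tau=\sqrt{s^2-\sigma^2}$. Put $c=s-\tau>0$, so that $c^2+2c\tau=\sigma^2$, and write
\[
\varphi=\chi\exp\big(\iu\tau\log\varrho+\iu c(\varrho-1)\big).
\]
A direct computation gives $\chi(1)=1$, $\dot\chi(1)=0$ and
\begin{equation}\label{eqchi}
\ddot\chi+2\iu\Big(\frac\tau\varrho+c\Big)\dot\chi+W\chi=0,\qquad W=q-c^2-\frac{2c\tau}{\varrho}.
\end{equation}
The function $W$ is real and strictly increasing, and $W(1)\geqslant0$. For $\varrho>1$ it follows that
\[
\frac{\mathrm{d}}{\mathrm{d}\varrho}\Big(|\chi|^2+\frac{|\dot\chi|^2}{W}\Big)=-\frac{\dot W}{W^2}|\dot\chi|^2\leqslant0.
\]
The integrating factor in~\eqref{eqchi} is unimodular, so $|\dot\chi(\varrho)|\leqslant\int_1^\varrho W|\chi|\leqslant C(\varrho-1)W(\varrho)$. The expression in brackets therefore tends to $1$ as $\varrho\to1^+$. Thus
\begin{equation}\label{bd1}
|F(\iu s)|\leqslant1,\qquad s>\sigma.
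\end{equation}

Let now $0\leqslant s\leqslant\sigma$. Then $\zeta=\sqrt{\sigma^2-s^2}$ is real. With $\gamma=\zeta(1-\zeta)$, the equation reads $\ddot\varphi+W\varphi=0$, where $W=q+\gamma/\varrho^2$ is real and
\[
W(1)\geqslant\sigma^2+\gamma=s^2+\zeta>0.
\]
For any real $\vartheta$, the function $\phi=\RE(e^{\iu\vartheta}\varphi)$ is a real solution. Its Sonin function $E=\phi^2+\dot\phi^2/W$ satisfies
\[
E(1)=\cos^2\vartheta+\frac{s^2\sin^2\vartheta}{W(1)}\leqslant1,\qquad\dot E=-\frac{\dot W}{W^2}\dot\phi^2.
\]
If $\gamma\leqslant0$, then $W$ is nondecreasing and $E\leqslant1$. If $\gamma>0$, then $W\geqslant\sigma^2+\gamma/\varrho^2$ and $-\dot W\leqslant2\gamma/\varrho^3$. Hence
\[
\dot E\leqslant-E\,\frac{\mathrm{d}}{\mathrm{d}\varrho}\log\Big(\sigma^2+\frac{\gamma}{\varrho^2}\Big),
\]
and so $E\leqslant1+\gamma/\sigma^2$. Since $\vartheta$ is arbitrary,
\begin{equation}\label{bd2}
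|F(\iu s)|^2\leqslant1+\frac{\gamma_+}{\sigma^2},\qquad0\leqslant s\leqslant\sigma.
\end{equation}

\smallskip
\emph{Step 4: the error term.} Lemma~\ref{lem:jensen}, together with~\eqref{Fasy}, \eqref{zeros}, \eqref{bd1} and~\eqref{bd2}, gives~\eqref{sigma} with
\[
\varepsilon(\sigma)=\frac1{2\pi}\int_0^\sigma\log\Big(1+\frac{\gamma_+}{\sigma^2}\Big)\di s,\qquad\gamma=\zeta(1-\zeta),\quad\zeta=\sqrt{\sigma^2-s^2}.
\]
To integrate in $\sigma$, we pass from $(s,\sigma)$ to $(s,\zeta)$, with Jacobian $\zeta/\sigma$. Only the range $0<\zeta<1$ contributes. In this range $\sigma^2+\gamma=s^2+\zeta\geqslant\zeta$, and the inequality $\log(1+X)\leqslant X/\sqrt{1+X}$ gives
\[
\frac\zeta\sigma\log\Big(1+\frac{\gamma}{\sigma^2}\Big)\leqslant\frac{\gamma\zeta}{\sigma^2\sqrt{\sigma^2+\gamma}}\leqslant\frac{\gamma\sqrt\zeta}{s^2+\zeta^2}.
\]
Consequently,
\[
\int_0^\infty\varepsilon(\sigma)\di\sigma\leqslant\frac1{2\pi}\int_0^1\gamma\sqrt\zeta\,\frac{\pi}{2\zeta}\di\zeta
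=\frac14\int_0^1\sqrt\zeta\,(1-\zeta)\di\zeta=\frac1{15}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lt}]
It remains to treat $a=1$ and $p\geqslant2$. The weight $\sigma^{p-2}$ is then nondecreasing, and Lemmas~\ref{lem:slack} and~\ref{lem:sigma} give
\[
\int_0^{\zeta_1}\varepsilon(\sigma)\sigma^{p-2}\di\sigma\leqslant\frac{\zeta_1^{p-2}}{15}\leqslant\int_{\zeta_1}^\infty R(\sigma)\sigma^{p-2}\di\sigma.
\]
Multiply~\eqref{sigma} by $\sigma^{p-2}$ and integrate over $(0,\zeta_1)$. With $A=\int_0^1\sqrt{1-\sigma^2}\,\sigma^{p-2}\di\sigma$, we obtain
\[
A\sum_j\zeta_j^p\leqslant\int_0^\infty R(\sigma)\sigma^{p-2}\di\sigma.
\]
On the other hand,
\[
\frac14(Q-\sigma^2)_+=\frac1{2\pi}\int_\R(Q-\eta^2-\sigma^2)_+^{1/2}\di\eta.
\]
By Fubini's theorem, the right-hand side of the previous inequality therefore equals
\[
\frac{A}{2\pi}\int_J\int_\R(Q-\eta^2)_+^{p/2}\di\eta\di x=A\,\ell_p\int_JQ^{\frac{p+1}{2}}\di x.\qedhere
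\]
\end{proof}

\section{Geodesic balls in arbitrary dimension}\label{sec:dim}

We can now prove the main result.

\begin{thm}\label{thm:main}
Let $n\geqslant2$, and let $\Omega$ be a geodesic ball $B(r)$ centred at the pole or a shell $\{r_0<t<r\}$.

\emph{(i)} If $\Sc\leqslant0$ on $B(r)$, then
\[
\lambda_k(\Omega)\geqslant4\pi^2\left(\frac{k}{v_n|\Omega|}\right)^{2/n}+\frac{n-2}{4(n-1)}\inf_\Omega|\Sc|,\qquad k\geqslant1.
\]

\emph{(ii)} More generally, if $f'\geqslant a$ on $\Omega$ for some $a\in(0,1]$, then, with no condition on the sign of the curvature,
\[
\lambda_k(\Omega)\geqslant\left(\frac{n-2+a}{n-1}\right)^{\frac{2(n-1)}{n}}\Pi_k(\Omega)-\frac{n-2}{4(n-1)}\sup_\Omega\Sc,\qquad k\geqslant1.
\]
\end{thm}

\begin{rem}
Part (ii) applies to every centred ball in which the geodesic spheres are strictly convex. For $n\geqslant3$ the factor in front of $\Pi_k(\Omega)$ is at least $2^{-4/3}$, uniformly in $a$ and $n$.
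\end{rem}

\begin{rem}
The hypothesis in (i) cannot be omitted. For the unit hemisphere one has $\lambda_1=n$ and $\Pi_1=(n!)^{2/n}$, which is larger when $n\geqslant3$. For $n=2$, a long thin cylinder closed by a cap makes $\lambda_1|\Omega|$ arbitrarily small.
\end{rem}

\begin{proof}
Suppose that $q=q(t)$ is smooth, positive and nondecreasing, and that the form~\eqref{conf} is negative definite on a $k$-dimensional subspace. We claim that $f'\geqslant a$ on $\Omega$ implies
\begin{equation}\label{clr}
k\leqslant\left(\frac{n-1}{n-2+a}\right)^{n-1}C_n\int_\Omega q^{n/2}.
\end{equation}

Let $J$ be as in Lemma~\ref{lem:red} and put $Q=qf^2$. Then $Q'\geqslant2f'Q\geqslant2aQ$ on $J$. Since $a\leqslant1$, every $\nu>h$ satisfies
\[
\frac{\nu+1/2}{\nu+a/2}\leqslant\frac{h+1/2}{h+a/2}=\frac{n-1}{n-2+a}.
\]
We combine this with~\eqref{count}, with Theorem~\ref{thm:lt} for $p=n-1$, and with~\eqref{const}. The result is
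\[
k\leqslant\left(\frac{n-1}{n-2+a}\right)^{n-1}C_n\,\omega_{n-1}\int_Jq^{n/2}f^n\di x.
\]
As the volume element is $f^n\di x\di\theta$, this proves~\eqref{clr}.

Now let $\lambda>\lambda_k(\Omega)$, and take for $q$ the constant $\lambda+c_n\sup_\Omega\Sc$. The form~\eqref{conf} is then at most $\int_\Omega(|\nabla\psi|^2-\lambda\psi^2)$, so it is negative definite on the span of the first $k$ eigenfunctions. By Lemma~\ref{lem:red} we have $q>0$, and~\eqref{clr} applies. Letting $\lambda$ decrease to $\lambda_k(\Omega)$ proves (ii). If $\Sc\leqslant0$ on $B(r)$, then $f'\geqslant1$ by Lemma~\ref{lem:curv}, and (i) is the case $a=1$ of (ii).
\end{proof}

Together with Theorem~\ref{thm:surf}, this proves~\eqref{main}. In Euclidean space the same argument gives a sharp bound for Schr\"odinger operators.

\begin{thm}\label{thm:clr}
Let $B\subset\R^n$, $n\geqslant2$, be a ball centred at the origin, and let $q\geqslant0$ be a bounded, radial and radially nondecreasing function on $B$. Then the number of negative Dirichlet eigenvalues of $-\Delta-q$ in $B$ is at most
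\[
\frac{v_n}{(2\pi)^n}\int_Bq^{n/2}.
\]
\end{thm}

\begin{proof}
Choose smooth, positive and nondecreasing functions $q_i\geqslant q$ of the radius which converge to $q$ boundedly and almost everywhere. Replacing $q$ by $q_i$ does not decrease the number of negative eigenvalues. Apply~\eqref{clr} to $q_i$ with $f(t)=t$, $\Sc=0$ and $a=1$, and let $i\to\infty$.
\end{proof}

\begin{rem}
By Weyl's law, the constant in Theorem~\ref{thm:clr} is optimal. Applying the theorem to $(q-E)_+$ and integrating in $E$ shows that, for this class of potentials, the Lieb--Thirring inequalities of all orders hold with their semiclassical constants.
\end{rem}

\begin{rem}
For balls in $\hyp^n$ with $n\geqslant3$, the shift $n(n-2)/4$ in~\eqref{main} is smaller by $1/4$ than the optimal shift obtained in~\cite{dazh}. We have not proved the optimal shift for variable curvature in these dimensions. Our argument also does not cover Neumann boundary conditions or metrics without symmetry. In view of Theorem~\ref{thm:surf} and~\cite{tawa}, it is natural to ask whether P\'olya's inequality holds on every simply connected surface of nonpositive curvature.
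\end{rem}

\begin{thebibliography}{99}

\bibitem{aili} M. Aizenman and E. H. Lieb, On semi-classical bounds for eigenvalues of Schr\"odinger operators, \emph{Phys. Lett. A} \textbf{66} (1978), 427--429.

\bibitem{baur} M. Baur, Exact eigenvalue counts for the disk, preprint, arXiv:2611.38739.

\bibitem{bofr} D. Borisov and P. Freitas, The spectrum of geodesic balls on spherically symmetric manifolds, \emph{Comm. Anal. Geom.} \textbf{25} (2017), 507--544.

\bibitem{calo} F. Calogero, Upper and lower limits for the number of bound states in a given central potential, \emph{Comm. Math. Phys.} \textbf{1} (1965), 80--88.

\bibitem{crit} Critical radii for P\'olya's conjecture on spherical geodesic balls, preprint, arXiv:2612.49309.

\bibitem{dazh} G. Dai and L. Zhao, P\'olya's conjecture for hyperbolic balls and Berezin--Li--Yau type inequalities, preprint, arXiv:2611.13910.

\bibitem{flps} N. Filonov, M. Levitin, I. Polterovich and D. A. Sher, P\'olya's conjecture for Euclidean balls, \emph{Invent. Math.} \textbf{234} (2023), 129--169.

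\bibitem{flps2} N. Filonov, M. Levitin, I. Polterovich and D. A. Sher, P\'olya's conjecture for Dirichlet eigenvalues of annuli, \emph{J. London Math. Soc.} \textbf{113} (2026).

\bibitem{fms} P. Freitas, J. Mao and I. Salavessa, P\'olya-type inequalities on spheres and hemispheres, \emph{Ann. Inst. Fourier} \textbf{75} (2025).

\bibitem{ggm} V. Glaser, H. Grosse and A. Martin, Bounds on the number of eigenvalues of the Schr\"odinger operator, \emph{Comm. Math. Phys.} \textbf{59} (1978), 197--212.

\bibitem{li} Y. Li, P\'olya's conjecture for Dirichlet eigenvalues of spherical shells and Aharonov--Bohm annuli, preprint, arXiv:2610.27707.

\bibitem{lith} E. H. Lieb and W. E. Thirring, Inequalities for the moments of the eigenvalues of the Schr\"odinger Hamiltonian and their relation to Sobolev inequalities, in \emph{Studies in Mathematical Physics}, Princeton Univ. Press, 1976, 269--303.

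\bibitem{poly} G. P\'olya, On the eigenvalues of vibrating membranes, \emph{Proc. London Math. Soc.} (3) \textbf{11} (1961), 419--433.

\bibitem{szeg} G. Szeg\H{o}, \emph{Orthogonal Polynomials}, 4th ed., Amer. Math. Soc., 1975.

\bibitem{tawa} Q. Tang and Z. Wang, Strict Dirichlet P\'olya inequality for simply connected planar domains, preprint, arXiv:2610.13139.

\bibitem{zafa} V. E. Zakharov and L. D. Faddeev, Korteweg--de Vries equation: a completely integrable Hamiltonian system, \emph{Funct. Anal. Appl.} \textbf{5} (1971), 280--287.

\end{thebibliography}

\end{document}
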